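\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\free}{\C\langle x\rangle}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Free loci and factorization]
{Free loci in low dimension and factorization of noncommutative polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a polynomial $f$ in noncommuting variables, the tuples $X$ of
$k\times k$ matrices with $\det f(X)=0$ form the $k$th level of the free
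locus of $f$. Helton, Klep and Vol\v{c}i\v{c} proved that if $f$ is
irreducible, then so is $\det f(X)$ for all large $k$. We study how large
$k$ has to be. For an irreducible linear pencil of size $n$ one may need
$k\ge n-1$. Our main result is that polynomials behave very differently:
if $f$ is given by a formula or a branching program of size $n$, then every
$k\ge(\log n)^{C\log\log n}$ works, where $C$ is an absolute constant.
At each such level the factorization of $\det f(X)$ reproduces that of $f$
up to stable association. We also show that $k$ of order $\log n$ is
necessary.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an element of the free algebra
$\free=\C\langle x_1,\dots,x_g\rangle$, and let $X=(X_1,\dots,X_g)$ range
over the tuples of complex $k\times k$ matrices. Then
\[
\Delta_k(f)=\det f(X_1,\dots,X_g)
\]
is an ordinary polynomial in $gk^2$ variables. The zero sets of these
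polynomials, for $k=1,2,\dots$, make up the \textbf{free locus} of $f$,
and we call $k$ the \textbf{level}.

A single level can lose much of the structure of $f$. The polynomial $f$
may vanish identically on $k\times k$ matrices, or it may be irreducible
while $\Delta_k(f)$ factors. For Hermitian linear pencils at level one this
loss is the subject of Kippenhahn's conjecture, which was disproved by
Laffey \cite{La}.

Taken together, the levels are much more faithful. Klep and
Vol\v{c}i\v{c} \cite{KV1} showed that they determine an irreducible monic
pencil up to similarity. Helton, Klep and Vol\v{c}i\v{c} \cite{HKV1,HKV2}
proved that $f$ is irreducible if and only if $\Delta_k(f)$ is irreducible
for all large $k$, and that these determinants then determine $f$ up to
stable association. This \emph{eventual irreducibility} underlies their
Nullstellensatz for the free algebra, and it was used recently to describe
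the multiplicative commutators of the free skew field \cite{KV2}.

To apply these results to a given $f$ one has to know which level to look
at. This raises two questions:
\begin{enumerate}
\item From which level on does an irreducible $f$ have an irreducible
determinant?
\item From which level on does this determinant determine $f$?
\end{enumerate}
The proofs in \cite{HKV1,HKV2} replace $f$ by a linear pencil and establish
the result for pencils. No bound that is valid for all irreducible pencils
can be sublinear in their size; see Section~\ref{S:examples}. To our
knowledge no sublinear bound has been published for polynomials either.

We measure $f$ by its \textbf{size}, the rank of its Hankel matrix; see
Section~\ref{S:prelim}. A formula with $s$ leaves gives size at most $2s$,
and a polynomial of degree $N$ with $t$ terms has size at most $t(N+1)$.
All logarithms are to base $2$. Our main result applies to both questions.

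\begin{theorem}\label{T:main}
There is an explicit nondecreasing function
\[
\tau(n)=(\log n)^{O(\log\log n)},
\]
independent of $g$, with the following property. Let $f,f'\in\free$ be
irreducible and of size at most $n$, and let $k\ge\tau(n)$. Then:
\begin{enumerate}
\item The polynomial $\Delta_k(f)$ is irreducible.
\item The polynomials $\Delta_k(f)$ and $\Delta_k(f')$ are proportional if
and only if $f$ and $f'$ are stably associated.
\end{enumerate}
\end{theorem}

The factors of a polynomial are no larger than the polynomial itself, so
the theorem describes the factorization of $\Delta_k(f)$ for every $f$. In
particular, the Nullstellensatz of \cite{HKV2} can be checked at one low
level.

\begin{corollary}\label{C:nullstellensatz}
Let $f,f'\in\free$ be nonzero and of size at most $n$, and let
$k\ge\tau(n)$.
\begin{enumerate}
\item If $\Delta_k(f')$ vanishes wherever $\Delta_k(f)$ does, then every
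irreducible factor of $f$ is stably associated to a factor of $f'$.
\item The polynomials $\Delta_k(f)$ and $\Delta_k(f')$ are proportional if
and only if $f$ and $f'$ have the same irreducible factors, with
multiplicities, up to stable association.
\end{enumerate}
\end{corollary}

A circuit with $s$ gates can compute a polynomial of degree $2^s$, but
these statements apply to it from level $s^{O(\log s)}$ on.

Let $\iota(n)$ be the least $k_0$ such that $\Delta_k(f)$ is irreducible
for all $k\ge k_0$ and all irreducible $f$ of size at most $n$, in any
number of variables. Thus $\iota(n)\le\tau(n)$. Our second result is a
bound in the other direction.

\begin{theorem}\label{T:lower}
For $n\ge7$ we have $\iota(n)>\frac12\log(n-3)$.
\end{theorem}

We do not close the gap between these two bounds. Bogdanov and Wee
\cite{BW} conjectured that polynomial identities of $k\times k$ matrices
need branching programs of size exponential in $k$. We show in
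Remark~\ref{R:gap} that $\iota(n)$ is polylogarithmic exactly when a weak
form of their conjecture holds.

As in \cite{HKV1}, we study a factorization of $\Delta_k(f)$ near block
diagonal tuples. What separates polynomials from pencils is that $f(Y)$ has
corank at most $\ell$ at level $\ell$, however complicated $f$ is. By
attaching at most $\ell^2$ auxiliary blocks to a singular tuple $Y$, we
obtain a family along which the lowest term of $\Delta_k(f)$ is a generic
determinant. Hence only one factor passes through $Y$. A degree count shows
that any two factors would meet at a small $Y$.

To keep the auxiliary blocks small, we need to know that polynomials of
moderate size are not identities of very small matrices. The degree bound of
Amitsur and Levitzki \cite{AL} is too weak for this, and the hitting sets of
\cite{FS} and of the recent papers \cite{BLM,Lu,O} use matrices of
polynomial dimension. The logarithmic bound of Arvind, Joglekar,
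Mukhopadhyay and Raja \cite{AJMR} concerns sparse polynomials, and the
polynomials that arise here need not be sparse. We therefore prove the
required estimate in full. The proof cuts words into pieces, as in
\cite{AJMR}, and adapts the rank concentration method of \cite{ASS,FSS}. It
also uses the fact, familiar from \cite{BK}, that a Weyl algebra in positive
characteristic links matrix algebras to commutative ones.

The paper is organized as follows. Section~\ref{S:prelim} collects facts
about size, factorization and pencils. Sections~\ref{S:tensors}
and~\ref{S:identities} prove the estimate on identities, and
Section~\ref{S:resolvents} applies it to inverses of pencils. We prove
Theorem~\ref{T:main} and derive its consequences in Section~\ref{S:proof}.
Section~\ref{S:examples} contains the lower bounds.

\section{Preliminaries}\label{S:prelim}

We write $M_k$ for $M_k(\C)$. For $f=\sum_u f_uu$ and a word $w$, put
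$fw^{-1}=\sum_u f_{uw}u$. Let $\mathcal D(f)$ be the span of all the
$fw^{-1}$, and let
\[
\size(f)=\dim\mathcal D(f).
\]
This is the rank of the Hankel matrix $(f_{uw})$, so it does not change when
all words are reversed. The following facts are standard; see \cite{BR}.
Both $\size(f+f')$ and $\size(ff')$ are at most $\size(f)+\size(f')$. A
polynomial of size $n$ can be written as
\begin{equation}\label{E:realization}
f=c^T\bigl(I-N(x)\bigr)^{-1}b,\qquad N(x)=N_1x_1+\dots+N_gx_g,
\end{equation}
with $b,c\in\C^n$ and strictly upper triangular $N_i\in M_n$. In particular
$\deg f<n$.

\begin{lemma}\label{L:factors}
If $f=pq\ne0$, then $p$ and $q$ have size at most $\size(f)$.
\end{lemma}

\begin{proof}
Let $w$ be a longest word occurring in $q$; we may assume $q_w=1$. Then
\[
fw^{-1}=\sum_{w=w_1w_2}q_{w_2}\,pw_1^{-1}=(1+\nu)(p),
\]
where the operator $\nu$ lowers degrees and preserves $\mathcal D(f)$. Hence
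$p=\sum_j(-\nu)^j(fw^{-1})$ lies in $\mathcal D(f)$, and so
$\mathcal D(p)\subseteq\mathcal D(f)$. For $q$, reverse all words.
\end{proof}

Amitsur proved that the algebra of generic matrices is a domain, whose
central quotient is a division algebra (see \cite[Chapter 3]{Ro}). We use
this in the following form.

\begin{theorem}\label{T:amitsur}
If $f$ is not an identity of $M_k$, then $\Delta_k(f)\ne0$.
\end{theorem}

Two square matrices $A,B$ over $\free$ are \emph{stably associated} if
$A\oplus I=P(B\oplus I)Q$ for identity matrices of suitable sizes and
matrices $P,Q$ invertible over $\free$. In that case $\det A(X)$ and
$\det B(X)$ are proportional at each level, and $A(X)$ and $B(X)$ have the
same corank. A full square matrix is an \emph{atom} if it is not invertible
and is not a product of two noninvertible square matrices. The $1\times1$
atoms are the irreducible polynomials, and a matrix stably associated to an
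atom is an atom \cite[Chapter 3]{Co}.

A \emph{pencil} of size $d$ is a matrix $L=A_0+A_1x_1+\dots+A_gx_g$ with
$A_i\in M_d$. Its value at $X$ is $L(X)=A_0\otimes I+\sum_iA_i\otimes X_i$.
For a subspace $S\subseteq\C^d$ put $L[S]=A_0S+\dots+A_gS$. The pencil is
\emph{semistable} if $\dim L[S]\ge\dim S$ for all $S$. It is \emph{stable}
if in addition the inequality is strict whenever $0\ne S\ne\C^d$.

Regarded as representations of the Kronecker quiver, the semistable pencils
form an abelian category of finite length \cite{Ki}. The subobjects of $L$
are the pairs $(S,L[S])$ with $\dim L[S]=\dim S$, and the simple objects are
the stable pencils. Two pencils are isomorphic if they differ by left and
right multiplication by constant invertible matrices. We also need the
following result; see \cite{FR,DM}.

\begin{theorem}\label{T:semistable}
A pencil $L$ of size $d$ is semistable if and only if some $L(X)$ is
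invertible. In that case such an $X$ exists at every level $k\ge d$.
\end{theorem}

\begin{lemma}\label{L:linearization}
An irreducible polynomial $f$ of size $n$ is stably associated to a
nonconstant stable pencil $L$ of size $d\le n+1$. Its coefficients satisfy
\begin{equation}\label{E:nondegenerate}
\bigcap_{i\ge1}\ker A_i=0,\qquad \sum_{i\ge1}\im A_i=\C^d.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $I-N(x)$ in \eqref{E:realization} is invertible over $\free$, so
the pencil
\[
\Lambda=\begin{pmatrix}I-N(x)&b\\ c^T&0\end{pmatrix}
\]
is stably associated to $f$. Hence $\Lambda$ is an atom, and it is semistable
by Theorems~\ref{T:amitsur} and~\ref{T:semistable}. A composition series
makes $\Lambda$ block triangular with stable diagonal blocks $L_j$. Thus
$\Lambda$ is a product of invertible matrices and of the matrices
$I\oplus L_j\oplus I$. So exactly one block $L$ is not invertible over
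$\free$, and $L$ is stably associated to $f$. It is nonconstant, because a
constant semistable pencil is invertible.

If $A_1,\dots,A_g$ all vanish on a line $S$, then $\dim L[S]\le1$. If their
images all lie in a hyperplane $H$, then $S=A_0^{-1}(H)$ has dimension at
least $d-1$ and $L[S]\subseteq H$. In both cases stability forces $d=1$, and
then $L$ is constant. This proves \eqref{E:nondegenerate}.
\end{proof}

\section{Tensors of small width}\label{S:tensors}

In this section $\F$ is any algebraically closed field.

\begin{definition}
Let $T\in V_1\otimes\dots\otimes V_m$, and let $I\subseteq\{1,\dots,m\}$ be an
interval. We write $T_I\subseteq\bigotimes_{i\in I}V_i$ for the span of the
contractions of $T$ with linear functionals on the factors outside $I$. The
\emph{width} of $T$ is $\max_I\dim T_I$.
\end{definition}

A homogeneous noncommutative polynomial of degree $m$ is a tensor with $m$
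factors, so it has a width.

\begin{remark}\label{R:width}
(a) If $I$ is divided into consecutive intervals $I_1,\dots,I_r$, then
$T_I\subseteq T_{I_1}\otimes\dots\otimes T_{I_r}$.

(b) If $T'\in T_I$ and $J\subseteq I$, then $T'_J\subseteq T_J$. So the width
of $T'$ is at most that of $T$.

(c) Each $\dim T_I$ is the rank of a matrix formed from the coefficients of
$T$. So the width does not increase when linear maps are applied to the
factors, or when the coefficients are reduced modulo a maximal ideal.

(d) If $M(x)$ is an $e\times e$ matrix of linear forms and $B$ is constant,
then $\tr\bigl(BM(x)^m\bigr)$ has width at most $e^2$. Indeed, the space
attached to $I$ lies in the span of the entries of $M(x)^{|I|}$.
\end{remark}

Let $\Xi$ be an affine space over $\F$. We identify $\F[\Xi]^{\otimes m}$
with the polynomial functions on $\Xi^m$. The $m$ components of a point of
$\Xi^m$ will be called its \emph{entries}.

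\begin{proposition}\label{P:few-points}
Let $0\ne P\in\F[\Xi]^{\otimes m}$ have width at most $\omega$, where
$\omega\ge2$. Then $P$ is nonzero at a point with at most
$\lfloor\log\omega\rfloor\bigl(2\lceil\log m\rceil+1\bigr)$ distinct entries.
\end{proposition}

The proof follows the doubling scheme of \cite{ASS,FSS}. It rests on the
next lemma, a form of rank concentration at a generic point.

\begin{lemma}\label{L:ball}
Let $U\ne0$ be a finite dimensional space of polynomial functions on
$\Xi^d$. There is a dense open set of points $s\in\Xi^d$ such that each
nonzero element of $U$ is nonzero at some point differing from $s$ in at
most $\log\dim U$ entries.
\end{lemma}

\begin{proof}
The condition says that the evaluations at finitely many such points span
$U^*$. It is open in $s$, so it is enough to find one $s$. We use induction
on $d$, the case $d=0$ being trivial.

Choose $a_0\in\Xi$ so that the restriction of $U$ to $\Xi^{d-1}\times\{a_0\}$
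has the largest possible dimension. Choose $a_1,\dots,a_e$ so that no nonzero
element of $U$ vanishes on all the slices $\Xi^{d-1}\times\{a_i\}$,
$0\le i\le e$. Let $Q_i$ consist of the restrictions to the $i$th slice of
those elements of $U$ that vanish on the earlier slices. Then
$\sum_i\dim Q_i=\dim U$ and $\dim Q_i\le\dim Q_0$. Hence
$\dim Q_i\le\frac12\dim U$ for $i\ge1$.

By induction, some $s'\in\Xi^{d-1}$ serves for all the nonzero $Q_i$. Put
$s=(s',a_0)$. Given $0\ne T\in U$, let the $i$th slice be the first on which
$T$ does not vanish. Then $T(s'',a_i)\ne0$ for some $s''$ differing from $s'$
in at most $\log\dim Q_i$ entries. If $i=0$ we are done. If $i\ge1$, then
$(s'',a_i)$ differs from $s$ in at most $\log\dim Q_i+1\le\log\dim U$ entries.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:few-points}]
Put $\ell=\lfloor\log\omega\rfloor\ge1$. We construct sets
$S_0\subseteq S_1\subseteq\dots\subseteq\Xi$ with $|S_j|\le2\ell j$ and with
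the following property: if $|I|\le2^j$, then every nonzero $T\in P_I$ is
nonzero at a point having at most $\ell$ entries outside $S_j$. The
proposition follows on taking $j=\lceil\log m\rceil$ and $T=P$.

Take $S_0=\emptyset$. Suppose $S_j$ is given, and let $2^j<|I|\le2^{j+1}$.
Divide $I$ into intervals $I'$ and $I''$ of length at most $2^j$. The
evaluations at points with at most $\ell$ entries outside $S_j$ span the duals
of $P_{I'}$ and $P_{I''}$. By Remark~\ref{R:width}(a), every nonzero
$T\in P_I$ is therefore nonzero at a point with at most $2\ell$ entries
outside $S_j$.

Consider all choices of such an $I$, of a subset $J\subseteq I$ with
$|J|\le2\ell$, and of values in $S_j$ for the entries in $I\setminus J$. There
are finitely many choices. Each one restricts $P_I$ to a space of functions
on $\Xi^{|J|}$ of dimension at most $\omega$. Pick $s_1,\dots,s_{2\ell}\in\Xi$
so that $(s_1,\dots,s_{|J|})$ satisfies Lemma~\ref{L:ball} for every nonzero
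space obtained in this way. Every nonzero $T\in P_I$ has a nonzero
restriction for some choice. Hence
$S_{j+1}=S_j\cup\{s_1,\dots,s_{2\ell}\}$ has the required property.
\end{proof}

\section{Identities of small width}\label{S:identities}

For $\omega\ge4$ put
\[
\beta(\omega)=\bigl\lceil3\,(54\lambda^2)^{1+\log\lambda}\bigr\rceil,
\qquad\text{where }\lambda=\log\omega.
\]

\begin{theorem}\label{T:identities}
Let $h$ be a nonzero homogeneous noncommutative polynomial over $\C$, in any
number of variables, with degree and width at most $\omega$. Then $h$ is not
an identity of $M_k$ for any $k\ge\beta(\omega)$.
\end{theorem}

We first work over an algebraically closed field $\F$ of characteristic $2$.
Let $\gamma(N,\omega)$ be the least $K$ such that $M_K(\F)$ has no nonzero
homogeneous identity of degree at most $N$ and width at most $\omega$. Larger
matrix algebras then have no such identity either. Substituting matrices
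supported on the superdiagonal shows that $\gamma(N,\omega)\le N+1$.

\begin{proposition}\label{P:squaring}
Let $R\ge2$ be an integer, let $\omega'=R^4\omega$, and let
$\kappa=\lfloor\log\omega'\rfloor(2\lceil\log R\rceil+1)$. Then
\[
\gamma(R^2,\omega)\le2\kappa\,\gamma(R,\omega').
\]
\end{proposition}

\begin{proof}
Choose $K=2^r$ with $\gamma(R,\omega')\le K\le2\gamma(R,\omega')$. Suppose
that $h=\sum_wh_ww\ne0$ is a homogeneous identity of $M_{\kappa K}(\F)$, of
degree $N\le R^2$ and width at most $\omega$. We will construct a nonzero
homogeneous identity of $M_K(\F)$ of degree at most $R$ and width at most
$\omega'$. This contradicts the choice of $K$.

\emph{Step 1: a Weyl algebra.}
Let $W$ be the $\F$-algebra generated by central elements $\hbar$ and
$\theta_{i\mu\nu}$ and by elements $u_1,\dots,u_r,v_1,\dots,v_r$, subject to
\[
[u_j,u_l]=[v_j,v_l]=0,\qquad [v_j,u_l]=\delta_{jl}\hbar.
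\]
Here $i$ indexes the variables of $h$, and $\mu,\nu\in\{0,1\}^r$. The ordered
monomials in $\theta,u,v$ form a basis of $W$ over $\F[\hbar]$. We have
$W/\hbar W=\F[\Xi]$, where $\Xi$ is the affine space with coordinates
$\theta,u,v$. Define a homomorphism $\Phi$ from the free algebra to $W$ by
\[
\Phi(x_i)=\sum_{\mu,\nu}\theta_{i\mu\nu}u^\mu v^\nu.
\]

In characteristic $2$, the derivations $\partial_j=\partial/\partial z_j$ act
on the $K$-dimensional space $\F[z_1,\dots,z_r]/(z_1^2,\dots,z_r^2)$. So each
point $\xi=(\vartheta,a,b)\in\Xi$ and each $\varepsilon\in\F$ give a
representation $\rho_{\xi,\varepsilon}\colon W\to M_K(\F)$, namely
\[
\hbar\mapsto\varepsilon^2,\qquad \theta\mapsto\vartheta,\qquad
u_j\mapsto a_j+\varepsilon z_j,\qquad v_j\mapsto b_j+\varepsilon\partial_j.
\]
It depends polynomially on $\varepsilon$, and it has two properties.
\begin{enumerate}
\item[(i)] For $y\in W$ with image $\bar y\in\F[\Xi]$, we have
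$\rho_{\xi,0}(y)=\bar y(\xi)I$.
\item[(ii)] Every tuple of $K\times K$ matrices equals
$\bigl(\rho_{\xi,1}\Phi(x_i)\bigr)_i$ for some $\xi$. To see this, take
$a=b=0$ and note that the operators $z^\mu\partial^\nu$ form a basis of
$M_K(\F)$.
\end{enumerate}

\emph{Step 2: cutting $h$.}
Put $m=\lceil N/R\rceil\le R$. In the $m$-fold tensor power of $W$ over
$\F[\hbar]$ consider
\[
\Theta=\sum_wh_w\sum_{w=w_1\cdots w_m}\Phi(w_1)\otimes\dots\otimes\Phi(w_m),
\]
where the words $w_j$ are nonempty. We claim that $\Theta\ne0$. If not, then
(ii) gives
\[
\sum_wh_w\sum_{w=w_1\cdots w_m}w_1(Y^{(1)})\otimes\dots\otimes w_m(Y^{(m)})=0
\]
for all tuples $Y^{(1)},\dots,Y^{(m)}$ of $K\times K$ matrices. Divide
$\{1,\dots,N\}$ into nonempty intervals $I_1,\dots,I_m$ of length at most $R$,
and take the component of degree $|I_j|$ in $Y^{(j)}$ for each $j$. It is the
image of $h\in h_{I_1}\otimes\dots\otimes h_{I_m}$ under the tensor product of
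the evaluation maps. By Remark~\ref{R:width}(b) and the choice of $K$, no
nonzero element of $h_{I_j}$ is an identity of $M_K(\F)$. So the matrix
entries of the evaluations span the dual of $h_{I_j}$, and the component does
not vanish identically. This proves the claim.

Write $\Theta=\hbar^e\Theta'$, where the image $P\in\F[\Xi]^{\otimes m}$ of
$\Theta'$ is nonzero. Let $J\subseteq\{1,\dots,m\}$ be an interval. Group the
terms of $\Theta$ according to the interval $I\subseteq\{1,\dots,N\}$ occupied
by the words $w_j$ with $j\in J$. Over $\F(\hbar)$, the contractions of one
group lie in the span of the image of $h_I$ under a fixed linear map, namely
the map that cuts a word into $|J|$ pieces in all ways and applies $\Phi$ to
each piece. There are at most $N^2$ intervals $I$. So $\Theta$ has width at
most $N^2\omega\le\omega'$ over $\F(\hbar)$, and by Remark~\ref{R:width}(c)
the width of $P$ is at most $\omega'$.

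By Proposition~\ref{P:few-points} there are $\xi_1,\dots,\xi_\kappa\in\Xi$ for
which the noncommutative polynomial
\[
h'=\sum_{j_1,\dots,j_m=1}^{\kappa}P(\xi_{j_1},\dots,\xi_{j_m})\,
y_{j_1}\cdots y_{j_m}
\]
is nonzero. It arises from $P$ by applying the linear map
$p\mapsto\sum_jp(\xi_j)y_j$ to each factor, so its width is at most $\omega'$.

\emph{Step 3: $h'$ is an identity of $M_K(\F)$.}
Let $Z_1,\dots,Z_\kappa\in M_K(\F)$. Put
$D_i=\bigoplus_{j=1}^\kappa\rho_{\xi_j,\varepsilon}\Phi(x_i)$, and let $C$ be
the block matrix with $Z_{j'}$ in position $(j,j')$. Evaluate $h$ at the
matrices $D_i(I+tC)$, cancel the last factor $I+tC$, and take the coefficient
of $t^{m-1}$. This gives
\[
\sum_wh_w\sum_{w=w_1\cdots w_m}w_1(D)\,C\,w_2(D)\,C\cdots C\,w_m(D)=0.
\]
Multiply on the left by the block row $(Z_1,\dots,Z_\kappa)$ and on the right
by the block column $(I,\dots,I)^T$. We obtain
\begin{equation}\label{E:cut}
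\sum_{j=(j_1,\dots,j_m)}\pi_j\Bigl(
(\rho_{\xi_{j_1},\varepsilon}\otimes\dots\otimes
\rho_{\xi_{j_m},\varepsilon})(\Theta)\Bigr)=0,
\end{equation}
where $\pi_j(B_1\otimes\dots\otimes B_m)=Z_{j_1}B_1\cdots Z_{j_m}B_m$. This
holds for every $\varepsilon$. So we may cancel $\varepsilon^{2e}$, which
replaces $\Theta$ by $\Theta'$, and then put $\varepsilon=0$. By (i), equation
\eqref{E:cut} becomes $h'(Z_1,\dots,Z_\kappa)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:identities}]
Let $R_j=2^{2^j}$, and let $J$ be least with $R_J\ge\omega$. Then
$2^J<2\lambda$. Apply Proposition~\ref{P:squaring} with
$R=R_{J-1},\dots,R_0$ in turn. All the widths that occur are at most
$\omega\prod_{j<J}R_j^4\le\omega^9$. So at each step
$2\kappa\le18\lambda(2\lambda+1)\le54\lambda^2$. Since $\gamma(2,\,\cdot\,)\le3$,
we get $\gamma(\omega,\omega)\le\beta(\omega)$.

Now extend the $2$-adic valuation to $\C$. Its residue field $\F$ is
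algebraically closed of characteristic $2$. Scale $h$ so that its
coefficients lie in the valuation ring and one of them equals $1$. The
reduction $\bar h$ is nonzero and has width at most $\omega$. Every tuple over
$\F$ lifts to the valuation ring. So if $h$ is an identity of $M_k$, then
$\bar h$ is an identity of $M_k(\F)$, and hence $k<\beta(\omega)$.
\end{proof}

\section{Inverses of stable pencils}\label{S:resolvents}

From now on we fix $n\ge2$ and put
\begin{equation}\label{E:constants}
K_0=\beta(n^2),\qquad
K=K_0\cdot\beta\bigl(4(n+1)^2K_0^2\bigr),\qquad
\tau(n)=21K_0^2K.
\end{equation}
Since $\log K_0=O(\log n)$, we have $\tau(n)=(\log n)^{O(\log\log n)}$.

\begin{lemma}\label{L:degree}
If $f\ne0$ has size at most $n$ and $k\ge K_0$, then $\Delta_k(f)$ is nonzero
and has degree $k\deg f$.
\end{lemma}

\begin{proof}
By \eqref{E:realization} and Remark~\ref{R:width}(d), the top homogeneous
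component $h$ of $f$ has degree and width at most $n^2$. By
Theorems~\ref{T:identities} and~\ref{T:amitsur} we have $\Delta_k(h)\ne0$. So
$\Delta_k(h)$ is the top homogeneous component of $\Delta_k(f)$.
\end{proof}

Let $L$ be a pencil of size $d$. A \emph{compression} of $L^{-1}$ is a matrix
\[
(I\otimes p^T)\,L(X)^{-1}(I\otimes q)\in M_d,
\]
where $X\in M_K^g$, the matrix $L(X)$ is invertible, and $p,q\in\C^K$.

\begin{proposition}\label{P:span}
Let $L=\bigoplus_eL_e$ be a direct sum of one pencil, or of two nonisomorphic
pencils, obtained by Lemma~\ref{L:linearization} from irreducible polynomials
of size at most $n$. Let $d_e$ be the size of $L_e$. Then the compressions of
$L^{-1}$ span $\bigoplus_eM_{d_e}$.
\end{proposition}

\begin{proof}
Let $0\ne B=\bigoplus_eB_e$ with $B_e\in M_{d_e}$, and put
\[
R_B(X)=(\tr\otimes\mathrm{id})\bigl((B\otimes I)L(X)^{-1}\bigr).
\]
We must show that $R_B$ does not vanish identically at level $K$.

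We first show this at all large levels. Write
$B_e=\sum_{j=1}^{r_e}b_{ej}c_{ej}^T$, where $r_e$ is the rank of $B_e$. Let
$\tilde L=\bigoplus_eL_e^{\oplus r_e}$, and stack the $b_{ej}$ and the $c_{ej}$
into vectors $b$ and $c$. Then
$R_B(X)=(c^T\otimes I)\tilde L(X)^{-1}(b\otimes I)$. With two new variables
$y,y'$, form the pencil
\[
\hat L=\begin{pmatrix}\tilde L&by\\ c^Ty'&0\end{pmatrix}.
\]
Suppose that $\dim\hat L[\hat S]<\dim\hat S$ for some subspace $\hat S$, and
let $S$ be the projection of $\hat S$ that forgets the last coordinate. We
have $\hat L[\hat S]\supseteq\tilde L[S]\oplus0$ and
$\dim\tilde L[S]\ge\dim S\ge\dim\hat S-1$. So equality holds throughout. It
follows that $c^TS=0$, that $b\in\tilde L[S]$, and that $(S,\tilde L[S])$ is a
subobject of $\tilde L$. By Schur's lemma there are subspaces
$W_e\subseteq\C^{r_e}$ such that $S$ and $\tilde L[S]$ both equal
$\bigoplus_e\C^{d_e}\otimes W_e$. For each $e$ the vectors $b_{ej}$ are
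independent, so $b\in\tilde L[S]$ forces $W_e=\C^{r_e}$. Then $c=0$, which is
false. Hence $\hat L$ is semistable. By Theorem~\ref{T:semistable} and the
Schur complement formula, $R_B$ is nonzero at every large level.

By Lemma~\ref{L:degree} there is $Y\in M_{K_0}^g$ with $L(Y)$ invertible. At
level $K_0m$ write
\[
X_i=Y_i\otimes I_m+\sum_{a,a'=1}^{K_0}E_{aa'}\otimes Z_{iaa'},
\qquad Z_{iaa'}\in M_m,
\]
where the $E_{aa'}$ are matrix units. Let $A_i$ be the coefficients of $L$,
and put
\[
M(z)=-\sum_{i,a,a'}L(Y)^{-1}(A_i\otimes E_{aa'})\,z_{iaa'}.
\]
This is a matrix of linear forms of size $s\le2(n+1)K_0$. For small $Z$ we have
$L(X)^{-1}=\sum_jM(Z)^j\bigl(L(Y)^{-1}\otimes I\bigr)$. So each $m\times m$
block of $R_B(X)$ is the value at $Z$ of a series
$\sum_j\tr\bigl(B'M(z)^j\bigr)$, with $B'\in M_s$ independent of $m$. Taking
$m$ large shows that one of these series is nonzero.

The unital algebra generated by the coefficients of $M(z)$ is spanned by
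words of length less than $s^2$. Hence this series has a nonzero homogeneous
component of degree less than $s^2$. By Remark~\ref{R:width}(d) that component
has width at most $s^2$. By Theorem~\ref{T:identities} it is not an identity of
$M_m$ for $m=K/K_0$. So $R_B$ is nonzero at level $K$.
\end{proof}

\section{The proof of Theorem~\ref{T:main}}\label{S:proof}

Let $f$ be irreducible of size at most $n$, and let $L=A_0+\sum_iA_ix_i$ be the
pencil of size $d$ given by Lemma~\ref{L:linearization}. At each level $k$, the
polynomial $\delta_k(X)=\det L(X)$ is a nonzero multiple of $\Delta_k(f)$.

Let $F$ divide $\delta_k$, where $k\ge K_0$. We make two observations. First,
$F$ is invariant under simultaneous conjugation, because $PGL_k(\C)$ is
connected and has no nontrivial characters. So $F$ has the same value at a
block triangular tuple as at its block diagonal part. Second, if $\ell$ and
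$k-\ell$ are at least $K_0$, then
$\delta_k(Y\oplus Y')=\delta_\ell(Y)\delta_{k-\ell}(Y')$ is a nonzero
polynomial. By unique factorization,
\begin{equation}\label{E:split}
F(Y\oplus Y')=F'(Y)F''(Y'),\qquad
F'\mid\delta_\ell,\quad F''\mid\delta_{k-\ell}.
\end{equation}

The next lemma is the central step.

\begin{lemma}\label{L:local}
Let $\ell\ge K_0$ and $k\ge\ell+\ell^2K+K_0$. Suppose that $\delta_k=FG$, and
define $F'$ and $G'$ by \eqref{E:split}. Then $F'$ and $G'$ have no common zero
in $M_\ell^g$.
\end{lemma}

\begin{proof}
Suppose that $F'(Y)=G'(Y)=0$. The corank $m$ of $L(Y)$ equals the corank of the
$\ell\times\ell$ matrix $f(Y)$. Hence $1\le m\le\ell$.

Consider the matrices
\begin{equation}\label{E:loop}
E=(A_i\otimes up^T)\,L(X)^{-1}(A_{i'}\otimes qv^T)=A_iMA_{i'}\otimes uv^T.
\end{equation}
Here $i,i'\ge1$ and $u,v\in\C^\ell$, and $M$ is the compression of $L^{-1}$
given by $X\in M_K^g$ and $p,q\in\C^K$. By Proposition~\ref{P:span} and
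\eqref{E:nondegenerate}, these matrices span $M_d\otimes M_\ell$. Each of them
induces a map
\[
\bar E\colon\ker L(Y)\longrightarrow\coker L(Y).
\]
Choose $t=m^2$ of them, $E_1,\dots,E_t$, so that the $\bar E_j$ form a basis of
the space of all such maps. Let $X^{(j)},i_j,i'_j,p_j,q_j,u_j,v_j$ be the data
of $E_j$. Since $k-\ell-tK\ge K_0$, there is a tuple $X^{(0)}$ of that level
with $L(X^{(0)})$ invertible. Put
$Y'=X^{(1)}\oplus\dots\oplus X^{(t)}\oplus X^{(0)}$.

For $z\in\C^t$ we modify $Y\oplus Y'$ to a tuple $X(z)$, as follows. For each
$j\ge1$, place $z_ju_jp_j^T$ in the block of the $i_j$th matrix that lies in
the row of $Y$ and the column of $X^{(j)}$. Place $q_jv_j^T$ in the block of
the $i'_j$th matrix that lies in the row of $X^{(j)}$ and the column of $Y$.
The tuple $X(0)$ is block triangular with diagonal part $Y\oplus Y'$, so
\begin{equation}\label{E:both-vanish}
F(X(0))=G(X(0))=0.
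\end{equation}
On the other hand, the Schur complement formula gives
\[
F(X(z))\,G(X(z))=\delta_{k-\ell}(Y')\,
\det\Bigl(L(Y)-\sum_{j=1}^tz_jE_j\Bigr).
\]
Choose bases of the source and target in which $L(Y)=0_m\oplus I$. We see that
the lowest homogeneous component of the right side is a nonzero multiple of
$\det\bigl(\sum_jz_j\bar E_j\bigr)$. This is the determinant of a generic
$m\times m$ matrix, so it is irreducible. By \eqref{E:both-vanish}, the lowest
homogeneous component of the left side is a product of two forms of positive
degree. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
(1) By Lemma~\ref{L:degree}, $\delta_k$ is not constant. Suppose that
$\delta_k=FG$ with $F$ and $G$ nonconstant. Write $k=k_1+\dots+k_r$ with
$K_0\le k_j<2K_0$; then $r\ge2$. Restrict to block diagonal tuples
$Y^{(1)}\oplus\dots\oplus Y^{(r)}$ with blocks of these sizes. By
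Lemma~\ref{L:degree}, the restriction $\prod_j\delta_{k_j}(Y^{(j)})$ has the
same degree as $\delta_k$. Hence the restrictions of $F$ and $G$ keep their
degrees too. They have the form $\prod_jF_j(Y^{(j)})$ and
$\prod_jG_j(Y^{(j)})$, with $F_jG_j$ proportional to $\delta_{k_j}$.

Some $F_j$ is nonconstant, and so is some $G_j$. For every $j$, at least one
of $F_j$ and $G_j$ is nonconstant. As $r\ge2$, we may renumber so that $F_1$
and $G_2$ are nonconstant. Choose zeros $Y^{(1)}$ of $F_1$ and $Y^{(2)}$ of
$G_2$. Put $Y=Y^{(1)}\oplus Y^{(2)}$ and $\ell=k_1+k_2<4K_0$. Then
\[
k\ge21K_0^2K\ge\ell+\ell^2K+K_0.
\]
Choose the remaining blocks so that their sum $Y'$ has
$\delta_{k-\ell}(Y')\ne0$. Both $F$ and $G$ vanish at $Y\oplus Y'$, so
\eqref{E:split} gives $F'(Y)=G'(Y)=0$. This contradicts Lemma~\ref{L:local}.

(2) Stably associated polynomials have proportional determinants. Conversely,
suppose that $\Delta_k(f)$ and $\Delta_k(f')$ are proportional, and let
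$L'=A_0'+\sum_iA_i'x_i$ be the pencil attached to $f'$. Fix a tuple of level
$k-K\ge K_0$ at which both pencils are invertible. Taking direct sums with it
shows that $\det L(X)$ and $\det L'(X)$ are proportional at level $K$.

Take logarithmic derivatives, moving $X_i$ in the direction $qp^T$. We find
that
\[
\tr(A_iM)=\tr(A_i'M')
\]
for every compression $M\oplus M'$ of $(L\oplus L')^{-1}$ and every $i\ge1$.
Some $A_i$ with $i\ge1$ is nonzero, so these compressions satisfy a nontrivial
linear relation. By Proposition~\ref{P:span}, the pencils $L$ and $L'$ are
isomorphic. Hence $f$ and $f'$ are stably associated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:nullstellensatz}]
By Lemma~\ref{L:factors}, the irreducible factors of $f$ and $f'$ have size at
most $n$. By Theorem~\ref{T:main}, their determinants are the irreducible
factors of $\Delta_k(f)$ and $\Delta_k(f')$, and two of these are proportional
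exactly when the factors are stably associated. Both statements now follow
from unique factorization and Hilbert's Nullstellensatz.
\end{proof}

\begin{remark}
Suppose that $f,f'\ne0$ are computed from the variables and $\pm1$ by circuits
with $s$ binary gates. Their sizes are at most $2^{s+1}$. So the condition in
Corollary~\ref{C:nullstellensatz}(2) is equivalent to the identity
\[
\det f(X)\det f'(X')=\det f'(X)\det f(X')
\]
at level $\tau(2^{s+1})=s^{O(\log s)}$. Identities between commutative integer
circuits can be tested in randomized polynomial time \cite{IM}. Hence one can
decide in randomized time $s^{O(\log s)}$ whether $f$ and $f'$ have the same
irreducible factors up to stable association, although their degrees may be
exponential.
\end{remark}

We also record a consequence for eigenvalues. A polynomial is \emph{composite}
if it equals $p(h)$ for some $h\in\free$ and some $p\in\C[t]$ of degree at
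least $2$. Vol\v{c}i\v{c} \cite{Vo} proved that if $f$ is nonconstant and not
composite, then $f-t$ is irreducible for all but finitely many $t\in\C$.

\begin{corollary}
Let $f$ be nonconstant, not composite, and of size less than $n$. If
$k\ge2\tau(n)+3$, then the Galois group of $\det\bigl(tI-f(X)\bigr)$ over the
function field of $M_k^g$ contains the alternating group on $k$ letters.
\end{corollary}

\begin{proof}
Write $\tau=\tau(n)$. Every $f-t$ has size at most $n$. At a level $m\ge\tau$,
Lemma~\ref{L:degree} shows that $\det(tI-f(X))$ has no nonconstant factor
depending on $t$ alone. By Theorem~\ref{T:main}, it is irreducible in $X$ for
almost every $t$. Hence it is irreducible in $(t,X)$. So $f(X)$ generically
has $m$ distinct eigenvalues, and the monodromy permutes them transitively.

Let $\Gamma$ be the Galois group at level $k$, which is the monodromy group.
For $\tau\le m\le k-\tau$, vary $X$ in $X\oplus X'$, where $X$ has level $m$
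and $X'$ is fixed and generic. This gives a subgroup of $\Gamma$ that is
transitive on $m$ eigenvalues and fixes the others. If $m>k/2$, these $m$
eigenvalues are a union of blocks in any proper block system of $\Gamma$.
Taking $m=k-\tau$ and $m=k-\tau-1$ shows that $\Gamma$ is primitive. A
primitive group of degree $k$ having such a subgroup with $1<m<k/2$ contains
the alternating group \cite[Theorem 13.5]{Wi}. Now take $m=\tau$.
\end{proof}

\section{Examples}\label{S:examples}

We first show that every small polynomial identity delays irreducibility.

\begin{lemma}\label{L:example}
Let $h\ne0$ be an identity of $M_k$, and let $y,z$ be new variables. Then
$f=yz+h$ is irreducible and has size at most $\size(h)+3$, while $\Delta_k(f)$
is reducible.
\end{lemma}

\begin{proof}
The polynomial $yz$ has size $3$, and $\Delta_k(f)=\det Y\det Z$. Suppose that
$f=pq$ with $p$ and $q$ nonconstant, and grade by the total degree in $y$ and
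$z$. The top components of $p$ and $q$ multiply to $yz$. Neither is a scalar,
since otherwise $p$ or $q$ would be constant. After scaling we therefore have
$p=y+p_0$ and $q=z+q_0$, with $p_0$ and $q_0$ free of $y$ and $z$. The component
of degree one gives $yq_0+p_0z=0$. Hence $p_0=q_0=0$ and $h=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lower}]
The standard polynomial
$\sum_\sigma\operatorname{sgn}(\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(2k)}$ is
an identity of $M_k$ \cite{AL}. Its space $\mathcal D$ is spanned by the
standard polynomials in the subsets of the variables, so its size is at most
$4^k$. Apply Lemma~\ref{L:example} with $k=\lfloor\frac12\log(n-3)\rfloor$.
\end{proof}

\begin{remark}\label{R:gap}
We have $\iota(n)=(\log n)^{O(1)}$ if and only if there is $c>0$ such that, for
large $k$, every nonzero identity of $M_k$ has size at least $2^{k^c}$. One
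direction is Lemma~\ref{L:example}. For the other, a homogeneous polynomial
with degree and width at most $\omega$ has size at most $\omega(\omega+1)$. So
Theorem~\ref{T:identities} would hold with a polylogarithmic function in place
of $\beta$, and \eqref{E:constants} would then give a polylogarithmic $\tau$.
\end{remark}

Finally, Theorem~\ref{T:main} does not extend to pencils. Let $n\ge3$, let $u$
and $y$ be columns of $n-1$ variables each, and let
\[
L=\begin{pmatrix}(1-z)I_{n-1}&-u\\ -y^T&1\end{pmatrix}.
\]
This pencil is monic and its coefficients generate $M_n$. By \cite{HKV1}, its
determinant is irreducible at all large levels.

Now take a level $k\le n-2$, and suppose that $(I-Z)e=0$ with $e\ne0$. The
$n-1$ vectors $Y_je\in\C^k$ satisfy a nontrivial relation $\sum_jc_jY_je=0$.
Then $(c_1e,\dots,c_{n-1}e,0)$ lies in the kernel of the value of $L$. So the
irreducible polynomial $\det(I-Z)$ divides the determinant of $L$. It is a
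proper divisor, since at $Z=0$ that determinant equals
$\det\bigl(I-\sum_jY_jU_j\bigr)$. Thus the determinant of $L$ is reducible at
every level $k\le n-2$.

\end{document}
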